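\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{informal}{Theorem (Informal)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\title{No first-order Mott transition in the two-dimensional\\
half-filled Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cluster dynamical mean-field theory predicts that the half-filled Hubbard model on the square lattice has a first-order metal--insulator transition at low temperature. Later simulations indicate that this transition is an artifact, but a proof has been missing. We prove that on every connected periodic bipartite lattice in two dimensions, at every repulsion and every positive temperature, the model has exactly one periodic equilibrium state. Its free energy is therefore continuously differentiable. In any dimension, and also at zero temperature, we show that a first-order transition in the repulsion can occur only where there is N\'eel order. The proof starts from a quaternionic determinant identity that was recently used to simulate these models, and it applies even to perturbations that have a sign problem.
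\end{abstract}

\tableofcontents

\section{Introduction}

The Hubbard model is the standard setting for the Mott transition, in which repulsion turns a metal into an insulator. In dynamical mean-field theory the paramagnetic transition is of first order: a metal and an insulator coexist along a line in the plane of repulsion and temperature, and the double occupancy jumps across it~\cite{GKKR96}. Cluster extensions of the theory find such a line for the half-filled square lattice~\cite{PHK08}. Methods that retain long-range spin fluctuations find only a crossover~\cite{SGR15,LSDH26}.

The known theorems do not decide between these pictures. The Mermin--Wagner theorem forbids N\'eel order at positive temperature in two dimensions~\cite{Gho71,KT92}. A Mott transition, however, breaks no symmetry, and two-dimensional models with a continuous symmetry can have first-order transitions~\cite{vES02}. Convergent expansions do not reach the regime in dispute, where the repulsion is comparable to the bandwidth and the temperature is low.

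We settle the question for all values of the parameters.

\begin{informal}
On a two-dimensional bipartite lattice, the half-filled Hubbard model has a unique periodic equilibrium state at every $U>0$ and $T>0$. In particular, it has no first-order transition and no periodic phase with a broken symmetry.
\end{informal}

The result covers:
\begin{itemize}
\item the repulsive model at half filling on the square, honeycomb, Lieb and $\pi$-flux lattices, and on their multilayers;
\item the attractive model at any chemical potential, on bipartite and nonbipartite lattices alike.
\end{itemize}

Our starting point is an identity of Rayudu, Takahashi, Parekh and Zhao~\cite{RTPZ26}. They showed that Kramers symmetry makes the generating polynomial of pair insertions the square root of a determinant of a linear matrix pencil, and they used the resulting log-concavity to prove that a Markov chain mixes rapidly. We use the identity for a different purpose. It implies that in a pairing field of strength $\eta$, a single insertion has total influence $O(1/\eta)$ on the rest of space-time, whatever other insertions are present. We turn this bound into differentiability of the free energy.

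\subsection{Main results}

The sites form the set $\Z^d\times\{1,\dots,\nu\}$, on which $\Z^d$ acts by translations. We write $a_{x\sigma}$ for the fermionic annihilation operators, and
\[
n_x=n_{x\up}+n_{x\dn},\qquad \Delta_x=a_{x\dn}a_{x\up},\qquad P_x=\Delta_x^\dagger\Delta_x=n_{x\up}n_{x\dn}.
\]

\begin{definition}[Attractive Hubbard model]\label{def:model}
Let $U>0$, and let $h$ be a real symmetric, translation-invariant matrix of finite range whose nonzero off-diagonal entries form a connected graph. The Hamiltonian, without and with a pairing field, is
\begin{equation}
H=\sum_{x,y,\sigma}h_{xy}a^\dagger_{x\sigma}a_{y\sigma}-U\sum_xP_x,
\qquad
H_\eta=H-\eta\sum_x(\Delta_x+\Delta_x^\dagger).
\end{equation}
The chemical potential is part of $h$.
\end{definition}

The half-filled repulsive model on a bipartite lattice is
\begin{equation}\label{eq:rep}
H_{\rm rep}=-\sum_{x,y,\sigma}t_{xy}a^\dagger_{x\sigma}a_{y\sigma}+U\sum_x\left(n_{x\up}-\tfrac12\right)\left(n_{x\dn}-\tfrac12\right).
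\end{equation}
Here $t$ satisfies the same assumptions as $h$ and joins only sites with opposite sublattice signs $s_x=\pm1$. The substitution $a_{x\dn}\mapsto s_xa_{x\dn}^\dagger$ brings $H_{\rm rep}$ to the form in Definition~\ref{def:model}, up to a constant and an enlargement of the unit cell~\cite{Lie89}. Under this map, $\Delta_x+\Delta_x^\dagger$ corresponds to the staggered spin $2s_xS^1_x$. Everything below therefore applies to both models.

Fix a temperature $T\ge0$. Let $f(H_\eta)$ be the free energy per site in the thermodynamic limit, which at $T=0$ means the ground energy per site. The \emph{spontaneous order parameter} is
\begin{equation}
m^*=\lim_{\eta\downarrow0}\frac{f(H)-f(H_\eta)}{\eta}.
\end{equation}
For the repulsive model, $m^*$ is twice the spontaneous staggered magnetization.

An \emph{observable} is a local operator that is even in the fermions. It is \emph{symmetric} if it commutes with the group $U(2)$ generated by the particle number and the spin rotations of $H$. The hopping and interaction terms of \eqref{eq:rep} correspond to symmetric observables.

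A \emph{periodic equilibrium state} is a state that is invariant under $k\Z^d$ for some $k$ and minimizes the free energy per site~\cite{AM03}. For a Hermitian observable $O$ with translates $O_u$, define the concave function
\begin{equation}
f_{O,k}(t)=f\Big(H-t\sum_{u\in k\Z^d}O_u\Big).
\end{equation}
By the variational principle, every $k\Z^d$-invariant equilibrium state $\omega$ gives a tangent to $f_{O,k}$ at $t=0$, with slope $-\omega(O)/(\nu k^d)$. So if $f_{O,k}$ is differentiable at $0$ for all large $k$, then all periodic equilibrium states agree on $O$.

\begin{theorem}[Any dimension]\label{thm:any}
Let $d\ge1$ and $T\ge0$, and suppose that $m^*=0$. For every symmetric Hermitian observable $O$ and all large $k$, the function $f_{O,k}$ is differentiable at $0$. Hence all periodic equilibrium states agree on symmetric observables.
\end{theorem}

\begin{theorem}[Two dimensions]\label{thm:two}
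Let $d\le2$ and $T>0$. Then $H$ has exactly one periodic equilibrium state.
\end{theorem}

\begin{corollary}[No first-order Mott transition]\label{cor:mott}
Let $f(T,U)$ be the free energy per site of $H_{\rm rep}$.
\begin{enumerate}
\item If $d\le2$, then $f$ is continuously differentiable on $\{T>0,\ U>0\}$. The energy, the entropy and the double occupancy are continuous there.
\item In any dimension, at every point with $m^*=0$, $f$ is differentiable in $U$, and also in $T$ if $T>0$.
\item If a nonzero staggered magnetic field is added, the conclusion of part 2 holds at every point.
\end{enumerate}
\end{corollary}

\subsection{Related work}

\paragraph{Rigorous results for the Hubbard model.}
Lieb determined the spin and degeneracy of the ground state on a finite graph~\cite{Lie89}. Kubo and Kishi excluded charge order and on-site pairing in the half-filled repulsive model~\cite{KK90}. Koma and Tasaki bounded the magnetic and pairing correlations in two dimensions~\cite{KT92}. Each of these last two results concerns specific order parameters. To our knowledge, phase coexistence in two dimensions has been excluded only by expansions. These apply when $|t|/T$ or $t^2/(UT)$ is small~\cite{Uel99}, or at weak coupling~\cite{AMR05,GM10}.

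\paragraph{Uniqueness from a vanishing order parameter.}
The classical model for Theorem~\ref{thm:any} is the theorem of Lebowitz and Martin-L\"of that an Ising ferromagnet with zero spontaneous magnetization has one equilibrium state~\cite{LM72}. A translation-invariant version holds for plane rotators~\cite{BFL77}. Those proofs compare boundary conditions by monotonicity, and no such comparison is known for itinerant fermions.

\paragraph{Zeros and negative dependence.}
Positivity of determinants with Kramers symmetry is due to Wu and Zhang~\cite{WZ05}. The fermionic Lee--Yang theorem of~\cite{RMZT26} gives analyticity in a nonzero field. It does not address zero field, where the Mott transition is posed. Lemma~\ref{lem:pencil} is taken from~\cite{RTPZ26}, whose algorithm also builds on work of Chen and Liu~\cite{CL26}. Lemma~\ref{lem:stable} combines it with the Lieb--Sokal lemma~\cite{LS81} and is a close relative of the theorem in~\cite{RMZT26}. Our influence bound is a space-time form of a known property of negatively dependent measures on sets of fixed size~\cite{FM92,BBL09,PP14}. The point process we use is a variant of the auxiliary-field expansion of~\cite{RHJ99}. Conditioning on a sparse random set is a familiar device in inference~\cite{Mon08}.

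\subsection{Discussion}

Theorem~\ref{thm:two} rules out the coexistence of a metal and an insulator. It also rules out any periodic phase that breaks translations, rotations or time reversal, whatever its order parameter. Theorem~\ref{thm:any} shows that on an unfrustrated lattice, a first-order Mott transition between two paramagnets cannot occur in any finite dimension.

Several questions remain. We do not exclude first-order transitions at points with $m^*>0$, which can arise for $d\ge3$ or $T=0$. We prove differentiability and not analyticity, so continuous transitions remain possible; the attractive model is expected to have one of Berezinskii--Kosterlitz--Thouless type. We do not treat nonperiodic states. Finally, the proof does not apply to the repulsive model with doping or frustrating hopping.

\section{Technical overview}

\subsection{Trading a perturbation for a field}
We must show that $2f_{O,k}(0)-f_{O,k}(t)-f_{O,k}(-t)=o(t)$. We switch on a pairing field $\eta$ and take $t$ of order $\theta\eta$, for a small constant $\theta$. If $m^*=0$, the field changes the free energy by $o(\eta)$, which is $o(t)$. It then suffices to show that, in the field, first-order perturbation theory is accurate up to $\kappa t$, where $\kappa\to0$ as $\theta\to0$. The admissible size of the perturbation must be \emph{linear} in $\eta$ for this to work.

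\subsection{The influence of sparse insertions}
The linear scale comes from a sum rule. Inserting a pair annihilation at one space-time point lowers the expectation of every other pair annihilation and raises that of every pair creation. Particle conservation then bounds the sum of these changes by $1/\eta$. Stability of the generating polynomial extends the bound to products of pair operators. Insertions of density $\theta\eta$ therefore leave most of space-time almost unchanged.

\subsection{Perturbations with a sign problem}
A general perturbation destroys both Kramers positivity and stability. We use the interaction itself to get around this. Expanding in the operators $2^{n_x}$ produces a point process $X$ in space-time. By the equations of motion, every symmetric observable equals a local function of $X$ up to a small remainder. Reweighting $X$ by $\prod_c(1+\eps\varphi_c)$, for a bounded local function $\varphi$ of either sign, amounts to conditioning on $X$ in a sparse random set of cells. Each conditioned system has Kramers symmetry again, so the influence bound applies to it.

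\section{Kramers symmetry and stable polynomials}

We work on a finite torus $\Lambda$ whose side is a multiple of $k$, with $0<\eta\le1$. The inverse temperature is $\beta=M\ell$. For $T>0$ we take $\ell=1/T$ and $M=1$. For $T=0$ we take $\ell=1$ and let $M\to\infty$ at the end.

Tile $\Lambda$ by cubic \emph{blocks} $Q$ of side $k\ge2$. A \emph{cell} is a set $Q\times[j\ell,(j+1)\ell)$, and $n=M|\Lambda|/|Q|$ is the number of cells. Constants $C$ may depend on $h,U,k,\ell$ and on the data fixed in a statement. They never depend on $\Lambda$, $M$, $\eta$ or $\eps$.

\subsection{Pair operators and backgrounds}

Let $\Theta$ be the antiunitary map on $\C^\Lambda\otimes\C^2$ with $\Theta e_{x\up}=e_{x\dn}$ and $\Theta e_{x\dn}=-e_{x\up}$. Let $a(v)$ annihilate the mode $v$, antilinearly in $v$, and set $\Delta(v)=a(\Theta v)a(v)$. A \emph{pair operator} is $D=\Delta(v)$, with sign $\sigma=+1$, or $D=\Delta(v)^\dagger$, with sign $\sigma=-1$. It satisfies $D^2=0$. A \emph{shear} is an operator $1+zD$ with $z\ge0$. We also use
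\begin{equation}\label{eq:J}
J_x=2^{n_x}=1+n_x+P_x=2+2\Delta_x^\dagger\Delta_x-\Delta_x\Delta_x^\dagger .
\end{equation}

For even operators $A_1,\dots,A_r$ inserted at times $\beta>\tau_1\ge\dots\ge\tau_r\ge0$, define
\[
W=\Tr\big[e^{-(\beta-\tau_1)H_\eta}A_1e^{-(\tau_1-\tau_2)H_\eta}\cdots A_re^{-\tau_rH_\eta}\big].
\]
With $Z=\Tr e^{-\beta H_\eta}$, H\"older's inequality for trace norms gives
\begin{equation}\label{eq:holder}
|W|\le Z\prod_i\|A_i\|.
\end{equation}

\begin{definition}
A \emph{background} $B$ consists of a finite time-ordered list of insertions, each a shear or an operator $J_x$, and a set of cells that are \emph{switched off}. In those cells, $-UP_x$ is replaced by $Un_x$ in the Hamiltonian. We write $W(B)$ for the resulting trace. For further insertions $\mathcal A$, called \emph{probes}, we write $m_B(\mathcal A)=W(B+\mathcal A)/W(B)$.
\end{definition}

\subsection{Stability}

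A real polynomial is \emph{stable} if it does not vanish when all variables have positive imaginary part. We use the following standard facts~\cite{Wag11}.
\begin{itemize}
\item[(S1)] The class of polynomials that are stable or zero is closed under limits of bounded degree, under setting a variable to a real value, and under substitutions $w_i=t_is$ with $t_i>0$.
\item[(S2)] If $p=p_0+p_1w+p_2w'+p_3ww'$ is stable and $c\ge0$, then $p_0-cp_3$ is stable or zero~\cite{LS81}.
\item[(S3)] If $p$ is stable and multiaffine, then $\partial_i\partial_j\log p\le0$ at all real points where $p>0$~\cite{Bra07}.
\end{itemize}

A matrix is \emph{quaternionic} if its $2\times2$ blocks have the form $\bigl(\begin{smallmatrix}\alpha&-\bar\gamma\\\gamma&\bar\alpha\end{smallmatrix}\bigr)$. Let $G[\mathsf A,\mathsf B]$ keep the block rows in $\mathsf A$ and the block columns in $\mathsf B$, and let $D_y$ be block diagonal with blocks $y_i\mathbb I_2$.

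\begin{lemma}[{\cite[Sections 3 and 5.1]{RTPZ26}}]\label{lem:pencil}
If $G$ is a square quaternionic matrix, then $\det G[\mathsf A,\mathsf B]\ge0$ whenever $|\mathsf A|=|\mathsf B|$, and
\[
\Big(\sum_{|\mathsf A|=|\mathsf B|}\det G[\mathsf A,\mathsf B]\prod_{i\in\mathsf A}z_i\prod_{j\notin\mathsf B}y_j\Big)^2=\det\big(D_y+G^\dagger D_zG\big).
\]
\end{lemma}

The identity is stated there for positive $y$ and $z$, so it holds as an identity of polynomials.

\begin{lemma}[Stability]\label{lem:stable}
Every background has $W(B)>0$. For pair operators $D_1,\dots,D_j$ placed anywhere in the time order, $m_B(D_1\cdots D_j)\ge0$, and the \emph{probe polynomial}
\[
p_B(w)=m_B\Big(\prod_i(1+\sigma_iw_iD_i)\Big)
\]
is stable.
\end{lemma}

\begin{proof}
First consider the trace of a product of factors $1+\sigma_iw_iD_i$ and of second quantizations $\Gamma(\gamma)$, where each $\gamma$ is invertible and commutes with $\Theta$. Conjugation by $\Gamma(\gamma)$ maps pair operators to pair operators of the same sign. So we may collect the second quantizations into a single $\Gamma(\gamma)$ on the left. By continuity and (S1), we may assume $\det(1+\gamma)>0$. By adding factors with $v=0$, we may assume that both signs occur equally often.

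Put $\rho=\gamma(1+\gamma)^{-1}$ and $V_i=[\,v_i\ \ \Theta v_i\,]$. For an annihilator $i$ and a creator $j$, let $G_{ij}=V_i^\dagger\rho V_j$ if $j$ stands to the left of $i$, and $G_{ij}=-V_i^\dagger(1-\rho)V_j$ otherwise. These blocks are quaternionic. By Wick's theorem, the trace with the annihilators in $\mathsf A$ and the creators in $\mathsf B$ equals $\det(1+\gamma)\det G[\mathsf A,\mathsf B]\ge0$ if $|\mathsf A|=|\mathsf B|$, and it vanishes otherwise.

The generating polynomial is therefore $\det(1+\gamma)\prod_j(-w_j)$ times the sum in Lemma~\ref{lem:pencil}, evaluated at $z_i=w_i$ and $y_j=-1/w_j$. If all $w$ lie in the upper half-plane, then $D_y+G^\dagger D_zG$ has positive definite imaginary part and is invertible. This proves stability in the first case.

Now $J_x$ and the free evolution are second quantizations of the above kind. Shears are obtained by (S1). The factor $1+cP_x$ is obtained from $(1-w'\Delta_x^\dagger)(1+w\Delta_x)$ by (S2). The Trotter formula writes the evolution in any background as a limit of products of these operators. Hence all traces with pair operators are nonnegative, and the unnormalized probe polynomial is stable or zero.

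Finally, expand $W(B)$ in $U$, in $\eta$ and in the shears. All terms are nonnegative. One term has no interaction vertex, takes the $1$ from each shear, and takes $\Delta_x\Delta_x^\dagger$ from the field at every site. As the times of these field insertions merge, their product tends to the vacuum projector, so the trace tends to $1$. Thus $W(B)>0$.
\end{proof}

\subsection{The point process}

By \eqref{eq:J}, $-UP_x=Un_x+U-UJ_x$. Expand $W(B)$ in the terms $UJ_x$ in all cells that are not switched off. This writes $W(B)$ as an integral, over finite sets $X$ of space-time points, of a constant times $U^{|X|}$ times the weight of a background. The weights are positive, so they define a point process, with expectation $\E_B$. We omit the subscript when $B$ is empty.

Two properties follow directly from the expansion.
\begin{itemize}
\item[(P1)] Conditioning on the restriction $X_S$ of $X$ to a set $S$ of cells gives the background in which $S$ is switched off and $J$ is inserted at the points of $X_S$.
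\item[(P2)] Summing a function $\psi$ over ordered $j$-tuples of distinct points of $X$, in a cell that is not switched off, is the same as inserting $U^j\int\psi\,J_{x_1}(\tau_1)\cdots J_{x_j}(\tau_j)$. This remains true in the presence of any function of $X$ in the other cells.
\end{itemize}
A \emph{polynomial statistic} of a cell is a finite sum of such sums, with bounded $\psi$ and $j\ge0$. By \eqref{eq:holder}, each moment of a polynomial statistic under $\E$ is bounded by a constant.

\section{The influence of an insertion}

A \emph{move} adds one shear to a background or removes one. For a move from $B$ to $B'$, write $\delta m=m_{B'}-m_B$, and define its \emph{influence}
\[
\iota(x,\tau)=|\delta m(\Delta_x(\tau))|+|\delta m(\Delta_x^\dagger(\tau))|.
\]

\begin{lemma}[Influence of a move]\label{lem:influence}
Every move has the following properties.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_x\int_0^\beta\iota(x,\tau)\,d\tau\le1/\eta$.
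\item[(b)] If $v$ is a unit vector supported on a set $Y$ of sites, and $D$ is $\Delta(v)$ or $\Delta(v)^\dagger$, then $|\delta m(D(\tau))|\le\sum_{x\in Y}\iota(x,\tau)$.
\item[(c)] For probes $D_1,\dots,D_j$ and $w\in\{\mathrm i,2\mathrm i\}^j$, we have $p_{B'}(w)=e^\zeta p_B(w)$ with $|\zeta|\le2\sum_i|\delta m(D_i)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $B'$ adds the shear $1+zD$, where $D$ has sign $\sigma$. Apply (S3) to the probe polynomial of $D$ and a second pair operator $D'$ of sign $\sigma'$. Integrating in the first variable from $0$ to $\sigma z$ gives
\begin{equation}\label{eq:sign}
\sigma\sigma'\,\delta m(D')\le0 .
\end{equation}

(a) Conjugate every factor in a trace by $e^{s\sum_xn_x/2}$. The trace is unchanged, while each pair operator of sign $\sigma'$ is multiplied by $e^{-\sigma's}$. Differentiating at $s=0$ gives, in any background,
\begin{equation}\label{eq:ward}
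\eta\sum_x\int_0^\beta\big[m(\Delta_x(\tau))-m(\Delta_x^\dagger(\tau))\big]\,d\tau+\sum_i\sigma_iz_i\,m(D_i)=0 .
\end{equation}
The last sum runs over the shears $1+z_iD_i$ of the background. The probe $D_i$ stands next to its shear, and we used $(1+z_iD_i)D_i=D_i$.

Subtract \eqref{eq:ward} for $B$ from \eqref{eq:ward} for $B'$. By \eqref{eq:sign}, all the differences have the sign $-\sigma$. The only unmatched term comes from the new shear, and its modulus is $zm_B(D)/(1+zm_B(D))<1$. This proves (a).

(b) Extend $v$ to an orthonormal basis $v_1=v,\Theta v_1,v_2,\Theta v_2,\dots$ of the modes on $Y$. The form $(u,v)\mapsto a(\Theta u)a(v)$ is sesquilinear, so its trace does not depend on the basis. Since $\Delta(\Theta v)=\Delta(v)$, this gives $\sum_i\Delta(v_i)=\sum_{x\in Y}\Delta_x$. By \eqref{eq:sign}, the numbers $\delta m(\Delta(v_i))$ all have the same sign, and (b) follows. The adjoint is treated in the same way.

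(c) Write $w_i=\mathrm i\,t_i$, and let $\Phi(s,u)$ be the probe polynomial in $B$ with the factors $1+\sigma uD$ and $1+\sigma_ist_iD_i$. It is stable and affine in $u$. Fix a real $u$ between $0$ and $\sigma z$. Then $\Phi(0,u)>0$, and $\Phi(\cdot,u)$ has only real zeros by (S1).

For $\operatorname{Im}s>0$, the zero of $\Phi(s,\cdot)$, if there is one, lies in the closed lower half-plane. Hence $F(s)=-\partial_u\log\Phi(s,u)$ is a real rational function with $\operatorname{Im}F\ge0$ on the upper half-plane and no pole at $0$. Such a function has the form
\[
F(s)=c+bs+\sum_l\frac{\mu_l}{s_l-s},\qquad b,\mu_l\ge0,\quad s_l\in\mathbb R\setminus\{0\}.
\]
It follows that $|F(\mathrm i)-F(0)|\le b+\sum_l\mu_l/s_l^2=F'(0)$. Integrate this inequality in $u$ from $0$ to $\sigma z$. The left side bounds $|\zeta|$, and the right side gives $|\sum_it_i\sigma_i\,\delta m(D_i)|$.
\end{proof}

An operator $J_x$ can be added or removed in four moves, all at its own position. Indeed,
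\begin{equation}\label{eq:four}
J_x(1+\Delta_x)(1+\Delta_x^\dagger)=2\,(1+2\Delta_x^\dagger)(1+\tfrac12\Delta_x),
\end{equation}
as one checks on the four states of the site. The scalar factor does not affect $m$.

For a sequence of moves from $B^\circ$ to $B$, let $I(x,\tau)$ be the sum of their influences. Let $\|p\|$ be the sum of the moduli of the coefficients of $p$. A multiaffine polynomial is determined by its values on $\{\mathrm i,2\mathrm i\}^j$. So for $j$ on-site probes at the points $(x_i,\tau_i)$, part (c) gives
\begin{equation}\label{eq:relative}
\|p_B-p_{B^\circ}\|\le C_j\Big(e^{2\sum_iI(x_i,\tau_i)}-1\Big)\|p_{B^\circ}\|.
\end{equation}

The sum rule controls only the time integral of $I$, while \eqref{eq:relative} needs its values. The next lemma closes this gap. For a cell $c$ with block $Q$, let $\bar I_c$ be the integral of $I(y,\tau)$ over the time interval of $c$, summed over all $y$ within the range of $h$ from $Q$. Given $j$ points of $c$, place the three probes $\Delta_x,\Delta_x^\dagger,\Delta_x$ at each. Let $A_{c,j}$ be the integral of $\|p_{B^\circ}\|$ over all choices of the $j$ points.

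\begin{lemma}[Local comparison]\label{lem:local}
Let $g$ be a polynomial statistic of degree $r\ge1$. There is a constant $C$ with the following property. Suppose that $c$ is not switched off and contains no insertion at any stage of the sequence. If $\eta A_{c,1}\le1$ and $\bar I_c\le1/C$, then
\[
\big|\E_Bg_c-\E_{B^\circ}g_c\big|\le C\,\bar I_c\sum_{j=1}^rA_{c,j}.
\]
\end{lemma}

\begin{proof}
Fix a site $x$ of $c$. The operator $\Delta_x$ commutes with the insertions in other blocks. Hence, inside $c$, the function $m(\Delta_x(\tau))$ is continuous and piecewise differentiable, with derivative $m([H_\eta,\Delta_x](\tau))$. We have
\[
[H_\eta,\Delta_x]=-\sum_yh_{xy}\,(a_{y\dn}a_{x\up}+a_{x\dn}a_{y\up})+U\Delta_x-\eta\,(\Delta_x^\dagger\Delta_x-\Delta_x\Delta_x^\dagger).
\]
For $y\ne x$, the first bracket equals $2\Delta\big((e_{x\up}+e_{y\up})/\sqrt2\big)-\Delta_x-\Delta_y$. Its change under a move is bounded by Lemma~\ref{lem:influence}(b).

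The expectation of the last bracket is a signed sum of coefficients of the three-probe polynomial at $(x,\tau)$. Let $\alpha(\tau)$ be the norm of this polynomial in $B^\circ$. As long as $I(x,\tau)\le1$, \eqref{eq:relative} shows that its norm is at most $C\alpha(\tau)$ at every stage, and that a single move changes it by at most $C\alpha(\tau)\iota(x,\tau)$.

The same estimates hold for $\Delta_x^\dagger$. Summing over the moves, we obtain, almost everywhere and as long as $I(x,\tau)\le1$,
\[
|\partial_\tau I(x,\tau)|\le C\sum_{y:\ y=x\text{ or }h_{xy}\ne0}I(y,\tau)+C\eta\,\alpha(\tau)\,I(x,\tau).
\]
At some time in $c$ we have $I(x,\tau)\le\bar I_c/\ell$. Also $\eta\int\alpha\le\eta A_{c,1}\le1$. Gr\"onwall's inequality, started at that time, gives $I(x,\tau)\le C\bar I_c\le1$ throughout $c$, provided that $\bar I_c$ is small enough.

By \eqref{eq:J}, the expectation of a product of $j$ operators $J$ is a fixed linear combination of the coefficients of the corresponding $3j$-probe polynomial. The lemma now follows from \eqref{eq:relative} and (P2).
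\end{proof}

\section{Concentration of the point process}

For a function $\varphi$ of the configuration in one cell, let $\varphi_c$ denote its translate to the cell $c$.

\begin{proposition}\label{prop:conc}
Fix $K,L\ge1$ and $\kappa>0$. Fix a real polynomial statistic $g$ and a measurable function $\varphi$ with $|\varphi|\le K$ and $\varphi\le g$. There is a $\theta>0$ such that the following holds whenever $\eta\le\theta$ and $0<\eps\le\theta\eta$.

Let $R$ be a background with no cell switched off and with $W(R)\ge e^{-n}Z$. Suppose that it has at most $L\eps n$ insertions, each of norm at most $4$ and supported in one block. Let $\cI$ be a set of at least $(1-L\eps)n$ cells that contain no insertion of $R$. Then
\[
\E_R\prod_{c\in\cI}(1+\eps\varphi_c)\le\exp\big(\eps n\,(\E g+\kappa)\big).
\]
\end{proposition}

\begin{proof}
We take $\theta$ so small that $\eps K\le1/2$ and $\eps L\le1$. For $0\le t\le\eps$, let $\Xi(t)=\E_R\prod_{c\in\cI}(1+t\varphi_c)$. It suffices to prove $(\log\Xi)'(t)\le n(\E g+\kappa)$.

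\emph{Step 1: sparse conditioning.} Write $1+t\varphi_c=(1-tK)+t(K+\varphi_c)$, a sum of two nonnegative terms. Expanding the product defines a probability law on pairs $(S,X)$, where $S\subseteq\cI$ is the set of cells in which the second term is chosen. Denote its expectation by $\mathbf E$.

The extra weight depends on $X$ only through $X_S$. By (P1), the law of $X$ given $(S,X_S)$ is that of the background $B$ obtained from $R$ by switching off $S$ and inserting $J$ on $X_S$. Therefore
\begin{equation}\label{eq:deriv}
(\log\Xi)'(t)=\frac1{1-tK}\ \mathbf E\sum_{c\in\cI\setminus S}\E_B\varphi_c .
\end{equation}

Given $X$, each cell belongs to $S$ with probability at most $4\eps K$. The law of $X$ has density at most $3^n$ with respect to its law in $R$. Weighting by $e^{|X|}$ replaces $H_\eta$ by $H_\eta-(e-1)U\sum_xJ_x$. So H\"older's inequality, applied to this Hamiltonian, gives $W(R)\,\E_Re^{|X|}\le4^ne^{Cn}Z$. By Jensen's inequality and the lower bound on $W(R)$, we get $\mathbf E|X|\le Cn$. Consequently
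\[
\mathbf E|S|\le C\eps n,\qquad \mathbf E|X_S|\le C\eps n .
\]

\emph{Step 2: comparison with the unperturbed process.} Let $X^\circ$ be an independent sample of the process in the empty background, and include it in $\mathbf E$. Let $B^\circ$ be the background with $S$ switched off and $J$ inserted on $X^\circ_S$. By independence, $\mathbf E|X_S^\circ|\le C\eps n$.

By \eqref{eq:four}, we can pass from $B^\circ$ to $B$ in at most $4(L\eps n+|X_S|+|X_S^\circ|)$ moves. None of them takes place in a cell of $\cI\setminus S$. Lemma~\ref{lem:influence}(a) gives
\[
\mathbf E\sum_c\bar I_c\le C\eps n/\eta\le C\theta n .
\]

For fixed $S$, averaging over $X^\circ$ recovers the unperturbed system. The numbers $A_{c,j}$ are integrals of sums of nonnegative expectations $m_{B^\circ}$. So \eqref{eq:holder} gives $\mathbf E[A_{c,j}\mid S]\le C_j$ for $c\notin S$.

Call a cell \emph{good} if it lies in $\cI\setminus S$ and satisfies $\bar I_c\le\sqrt\theta$ and $\eta A_{c,1}\le1$. By Markov's inequality, the expected number of other cells is at most $C\sqrt\theta\,n$.

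\emph{Step 3: summation.} In a good cell we use $\varphi\le g$ and Lemma~\ref{lem:local}. In the other cells we use $\varphi\le K$. This gives
\[
\mathbf E\sum_{c\in\cI\setminus S}\E_B\varphi_c\le\mathbf E\sum_{c\text{ good}}\mathbf E[g_c(X^\circ)\mid S,X^\circ_S]+C\sqrt\theta\,n .
\]
If the sum on the right ran over all cells, its expectation would be exactly $n\,\E g$. By the Cauchy--Schwarz inequality, the omitted cells contribute at most $(C\sqrt\theta\,n)^{1/2}(n\,\E g^2)^{1/2}\le C\theta^{1/4}n$ in absolute value. Together with \eqref{eq:deriv}, this yields $(\log\Xi)'(t)\le n(\E g+C\theta^{1/4})$. We now choose $\theta$ small.
\end{proof}

\section{Differentiability of the free energy}

\subsection{Observables as functions of the point process}

A \emph{combination} in a cell is a finite complex measure $\mu$ on time-ordered lists $(A_1,\dots,A_r)$ of even operators in that cell. Its \emph{mass} is $\int\prod_i\|A_i\|\,d|\mu|$. Two combinations are \emph{equivalent} if they give the same trace in the presence of arbitrary insertions in the other cells, with no cell switched off. By (P2), a polynomial statistic is a combination of lists of operators $J$.

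Fix a symmetric Hermitian observable $O$. By Lemma~\ref{lem:algebra}(b), it is a polynomial in finitely many operators $J_x$ and $[H,J_x]$. Take $k$ large and shift the tiling, so that all these sites $x$ lie in one block $Q$, farther than twice the range of $h$ from its complement.

\begin{lemma}\label{lem:link}
For every $\delta>0$ there are a complex polynomial statistic $u$ and a number $L_0$ such that the following holds for all small $\eta$. The operator $O$, inserted at the initial time of a cell with block $Q$, is equivalent to $u+\mu$. Here $\mu$ is a combination of mass at most $\delta$, and its lists consist of at most $L_0$ shears of norm at most $2$.
\end{lemma}

\begin{proof}
Let the cell start at time $0$. Replace each $[H,J_x]$ by $[H_\eta,J_x]$, which leaves a remainder of mass $O(\eta)$. Consider one of the resulting monomials $A_1\cdots A_r$. Choose $s<\ell$ and smooth probability densities $\psi_1,\dots,\psi_r$ supported in disjoint subintervals of $(0,s)$, in decreasing order of time.

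The derivative of a trace with respect to the time of $A_i$ is the trace with $[H_\eta,A_i]$ in place of $A_i$. There are no jumps, because $A_i$ commutes with the insertions in other blocks. Move $A_1$ from time $0$ to a time $\tau_1$ distributed according to $\psi_1$. Then move $A_2$ to a time $\tau_2$ distributed according to $\psi_2$, and so on. The order is never changed, and the remainder has mass $O(s)$.

Integration by parts replaces $\int\psi_i(\tau)[H_\eta,J_x](\tau)\,d\tau$ by $-\int\psi_i'(\tau)J_x(\tau)\,d\tau$. The main term now involves only operators $J$, with bounded time densities. By (P2), it is a polynomial statistic $u$, and $u$ does not depend on $\eta$.

The lists in the remainder have bounded length and consist of even operators on $Q$. By Lemma~\ref{lem:algebra}(a) and the identity $D=(1+D)-1$, these operators have a basis of products of shears $1+D$ with $\|D\|=1$. Expanding in this basis multiplies the mass by a constant that does not depend on $s$ or $\eta$. We now choose $s$ and $\eta$ small.
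\end{proof}

Write $O_Q$ for the translate of $O$ to the block $Q$, and $\langle O\rangle_\eta$ for its expectation in the Gibbs state of $H_\eta$ on $\Lambda$.

\begin{proposition}\label{prop:quantum}
For every $\kappa>0$ there is a $\theta>0$ such that, if $\eta\le\theta$ and $0<\eps\le\theta\eta$, then
\[
\Tr\Big[\Big(e^{-\ell H_\eta}\prod_Q(1+\eps O_Q)\Big)^M\Big]\le3Z\exp\big(\eps n\,(\langle O\rangle_\eta+\kappa)\big).
\]
\end{proposition}

\begin{proof}
Take $\delta=\min\{1,\kappa/5\}$, and apply Lemma~\ref{lem:link} in each cell. The trace becomes a sum over sets $\cR$ of cells and over backgrounds $R$ formed by one list of $\mu$ in each cell of $\cR$:
\begin{equation}\label{eq:expand}
\sum_\cR\eps^{|\cR|}\int d\mu^{\otimes\cR}(R)\;W(R)\;\E_R\prod_{c\notin\cR}(1+\eps u_c).
\end{equation}

We first truncate $u$. Let $N$ be the number of points in the cell. Choose a polynomial statistic $g_0\ge2|u|^2$ that is a positive combination of falling factorials of $N$. Choose $K\ge1$ so that $g_0/K$ has mass at most $\delta$. Let $\varphi$ be $\operatorname{Re}u$ truncated to $[-K,K]$, and put $g=\operatorname{Re}u+g_0/K$. Then $\varphi\le g$. For $\eps K\le1$,
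\[
|1+\eps u|\le1+\eps\operatorname{Re}u+\tfrac12\eps^2|u|^2\le1+\eps\varphi+\eps g_0/K .
\]
By \eqref{eq:holder}, we also have $\E g\le\langle O\rangle_\eta+2\delta$.

Take absolute values in \eqref{eq:expand}, and use (P2) to move the terms $g_0/K$ into the background. We obtain an upper bound of the same form, with $u$ replaced by $\varphi$ and $\mu$ replaced by a positive combination of mass at most $2\delta$. Its lists consist of a bounded number of shears or operators $J$, each of norm between $1$ and $4$.

Put $b=K+\|O\|+6$. We split the sum into three parts, using \eqref{eq:holder} to bound $W(R)/Z$ in the first two.
\begin{itemize}
\item If $|\cR|\le b\eps n$ and $W(R)\ge e^{-n}Z$, then Proposition~\ref{prop:conc} applies with a fixed $L$ and with $\delta$ in place of $\kappa$. These terms contribute at most
\[
Z(1+2\eps\delta)^ne^{\eps n(\E g+\delta)}\le Ze^{\eps n(\langle O\rangle_\eta+5\delta)}.
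\]
\item The terms with $|\cR|>b\eps n$ contribute at most $Ze^{\eps Kn}e^{-b\eps n}(1+2e\eps\delta)^n\le Ze^{-\eps n\|O\|}$.
\item The terms with $W(R)<e^{-n}Z$ contribute at most $Ze^{-n}e^{\eps Kn}(1+2\eps\delta)^n$. For small $\eps$, this is at most $Ze^{-\eps n\|O\|}$.
\end{itemize}
Since $\langle O\rangle_\eta\ge-\|O\|$, the claim follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Let $Z(\eta,t)=\Tr\exp\big[-\beta(H_\eta-t\sum_QO_Q)\big]$. Conjugation by $e^{\mathrm i\pi\sum_xn_x/2}$ reverses the sign of $\eta$ and fixes $O$. So $Z(\eta,t)$ is even and convex in $\eta$, and $Z(0,t)\le Z(\eta,t)$.

Fix $\kappa>0$, and take a $\theta$ for which Proposition~\ref{prop:quantum} holds for both $O$ and $-O$. Put $\eps=\theta\eta$ and $t=\eps/\ell$. We use the inequality $\Tr e^{M(A+B)}\le\Tr(e^Ae^B)^M$ for Hermitian $A$ and $B$~\cite{Ara90}. The operators $O_Q$ commute with one another, and $e^{\pm\eps O}\le e^{C\eps^2}(1\pm\eps O)$ for small $\eps$. Hence
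\[
\log Z(0,\pm t)\le\log Z(\eta,0)+\log3+\eps n\big(\pm\langle O\rangle_\eta+\kappa+C\eps\big).
\]

Add the two inequalities, which cancels $\langle O\rangle_\eta$, and divide by $\beta|\Lambda|$. Note that $\eps n/(\beta|\Lambda|)=t/|Q|$. Let $\Lambda$ grow, and if $T=0$ also let $M\to\infty$. We get
\[
\frac{2f_{O,k}(0)-f_{O,k}(t)-f_{O,k}(-t)}{t}\le\frac{2\ell}{\theta}\cdot\frac{f(H)-f(H_\eta)}{\eta}+\frac{2(\kappa+C\eps)}{|Q|}.
\]
As $\eta\downarrow0$, the left side tends to the jump of the derivative of the concave function $f_{O,k}$ at $0$. The first term on the right tends to $2\ell m^*/\theta=0$. Since $\kappa$ is arbitrary, the jump vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Lemma~\ref{lem:MW}, applied to the sum of $\Delta_x$ over a unit cell, gives $m^*=0$. By Theorem~\ref{thm:any}, all periodic equilibrium states agree on symmetric observables.

The observables on a finite set of sites form a representation of $U(2)$. Each of its nontrivial irreducible components is spanned by operators that have nonzero charge under the particle number or under the spin along some axis. By Lemma~\ref{lem:MW}, applied to such an operator $O$ and to $\mathrm iO$, every periodic equilibrium state vanishes on $O$. So any two such states coincide. Existence is standard~\cite{AM03}.
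\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mott}]
A change of $U$ or of $1/T$ in \eqref{eq:rep} is a translation-invariant perturbation by symmetric observables. It is a finite sum of perturbations of period $k$. A concave function that is differentiable along finitely many directions is differentiable on their span. Part 2 therefore follows from Theorem~\ref{thm:any}.

For $d\le2$ and $T>0$ we have $m^*=0$. The function $f/T$ is concave in $(1/T,U/T)$, and a differentiable concave function has a continuous gradient. This proves part 1.

For part 3, rotate the staggered field to the third axis, and call its strength $\lambda\ne0$. It corresponds to an on-site potential in the attractive model, so Definition~\ref{def:model} still applies. By spin rotation invariance, $f(H_\eta)$ is a Lipschitz function of $\sqrt{\lambda^2+4\eta^2}$. Hence $m^*=0$, and Theorem~\ref{thm:any} applies.
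\end{proof}

\appendix

\section{Generators of the observable algebras}

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item[(a)] On a set of at least two sites, the pair operators generate all even operators.
\item[(b)] Every symmetric observable is a polynomial in the operators $J_x$ and $[H,J_x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By polarization, the operators $\Delta(v)$ span all products $a_pa_q$ of two annihilation operators. For distinct modes $p,q,r$, we have $[a_pa_q,a_q^\dagger a_r^\dagger]=-a_r^\dagger a_p$. Further commutators give $n_p-n_q$ and $n_p+n_q-1$. So we obtain all quadratic operators, and these generate the even algebra.

(b) By skew Howe duality~\cite{How89}, the operators on a finite set of sites that commute with $U(2)$ are generated by $E_{xy}=\sum_\sigma a_{x\sigma}^\dagger a_{y\sigma}$, with $x$ and $y$ in that set. The operator $E_{xx}=n_x$ is a polynomial in $J_x$. By the Leibniz rule, $[H,n_x]$ is a polynomial in $J_x$ and $[H,J_x]$. For $x\ne y$,
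\[
[n_y,[H,n_x]]=h_{xy}(E_{xy}+E_{yx}),\qquad[n_x,E_{xy}+E_{yx}]=E_{xy}-E_{yx}.
\]
This gives $E_{xy}$ whenever $h_{xy}\ne0$. For distinct sites we have $[E_{xy},E_{yz}]=E_{xz}$, so connectivity gives all the remaining $E_{xy}$.
\end{proof}

\section{A Mermin--Wagner bound}

We record the form of the complex rotation argument of~\cite{MS77,KT92} that we need.

\begin{lemma}\label{lem:MW}
Let $d\le2$ and $T>0$. Let $\cN=\sum_x\cN_x$ be the particle number or the total spin along some axis. Suppose that an observable $O$ satisfies $[\cN,O]=qO$ with $q\ne0$. Then for every $k$, the function $f_{O+O^\dagger,k}$ has derivative zero at $0$.
\end{lemma}

\begin{proof}
Let $H(t)=H-t\sum_{u\in k\Z^d}(O_u+O_u^\dagger)$ on a large torus. It suffices to show that the Gibbs expectation $\langle O\rangle_t$ tends to zero as $t\to0$, uniformly in all large tori.

For $0<\alpha\le1$ and $r\ge2$, put
\[
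\phi(x)=\operatorname{sgn}(q)\,\alpha\max\Big\{0,\log\frac r{1+|x|}\Big\},\qquad V=\exp\Big(\sum_x\phi(x)\cN_x\Big).
\]
The function $\phi$ varies by a bounded amount on the support of $O$. Hence $\|V^{-1}OV\|\le Cr^{-|q|\alpha}$.

The interaction commutes with $V$. Each hopping term is multiplied by the exponential of a difference of values of $\phi$, so its Hermitian part changes only at second order in that difference. Since $d\le2$, the Hermitian part of $V^{-1}HV-H$ has norm at most $C\alpha^2\log r$. Only $O(r^2)$ terms of the perturbation are changed by $V$, each by at most $C|t|r^{|q|}$.

We conjugate by $V$ inside the trace and use $\|e^A\|_1\le\Tr e^{(A+A^\dagger)/2}$. This gives
\[
|\langle O\rangle_t|\le Cr^{-|q|\alpha}\exp\Big(\frac CT\big(\alpha^2\log r+|t|\,r^{2+|q|}\big)\Big).
\]
Choose $\alpha$ so that $C\alpha/T\le|q|/2$. Let $t\to0$, and then let $r\to\infty$.
\end{proof}

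\end{document}
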